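\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\CP}{{\mathbb{CP}^\infty}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\BPn}[1][n]{BP\langle #1\rangle}
\newcommand{\pser}{\langle p\rangle}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{definition}
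\newtheorem{definition}[theorem]{Definition}

\title{The commutativity of truncated Brown--Peterson spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hahn and Wilson constructed forms of the truncated Brown--Peterson spectrum \(\BPn\) that are \(\E_3\)-algebras over \(MU\). We show that this is best possible. If \(p\) is odd and \(n\geq 3\), or if \(p=2\) and \(n\geq 5\), then no form of \(\BPn\) is an \(\E_4\)-algebra over \(MU\), and no form is an \(\E_5\)-ring. The previous obstructions began at \(\E_{2(p^2+2)}\). The main step is to show that either structure would force the coefficient ring to be closed under a power operation that ordinarily requires an \(\E_7\)-structure. Two Adem relations then lead to polynomial equations with no solution.
\end{abstract}

\maketitle

\section{Introduction}

A quotient of a commutative ring is commutative, but a quotient of a commutative ring spectrum may keep any amount of commutativity, or lose its multiplication altogether. Beaudry, Hill, Lawson, Shi and Zeng examined this for quotients of \(H\F_2\wedge H\F_2\) \cite{BHLSZ}. They found that among the quotients by sets of Milnor generators, the proper ones with a multiplication are exactly the truncations, with coefficient rings \(\F_2[\xi_1,\dots,\xi_k]\). The reason is that a multiplication on a quotient forces its ideal to be closed under the Dyer--Lashof operation \(Q_1\), although the quotient need not carry that operation.

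Their truncations are the mod-\(2\) counterparts of a much older family: the quotients \(\BPn\) of complex bordism, with coefficient rings \(\Z_{(p)}[v_1,\dots,v_n]\). It is a long-standing problem to decide how commutative these can be. The answer depends on which ideal is killed, as Strickland observed \cite{Strickland}, so one asks about all \emph{forms} of \(\BPn\) at once (Definition~\ref{def:form}). There are commutative forms for \(n\leq 1\), and also for \(n=2\) at the primes \(2\) and \(3\), by work of Lawson--Naumann \cite{LawsonNaumann} and Hill--Lawson \cite{HillLawson}. For every \(n\) and \(p\), Hahn and Wilson produced a form that is an \(\E_3\)-algebra over \(MU\), and used it to prove redshift \cite{HahnWilson}. In the other direction, Lawson \cite{Lawson} and Senger \cite{Senger} showed that \(\BPn\) is not an \(\E_{2(p^2+2)}\)-ring when \(n\geq 4\).

This leaves a gap that grows with the prime. The obstructions of Lawson and Senger apply equally to \(BP\), which is an \(\E_4\)-ring by a theorem of Basterra--Mandell \cite{BasterraMandell}. In this paper we find a much earlier obstruction, caused by the truncation itself, and use it to close the gap for algebras over \(MU\).

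\subsection*{Overview and results}

Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose that \(p\) is odd and \(n\geq 3\), or that \(p=2\) and \(n\geq 5\). Then
\begin{enumerate}
\item no form of \(\BPn\) is an \(\E_4\)-algebra over \(MU\), and
\item no form of \(\BPn\) is an \(\E_5\)-ring.
\end{enumerate}
In the first statement, \(MU\) may be replaced by any commutative ring spectrum whose homotopy is even, is torsion-free, and maps onto \(\pi_*\BPn\).
\end{theorem}

Together with the existence theorem of \cite{HahnWilson}, this gives an exact answer.

\begin{corollary}\label{cor:exact}
For \(n\) and \(p\) as in Theorem~\ref{thm:main}, some form of \(\BPn\) is an \(\E_k\)-algebra over \(MU\) if and only if \(k\leq 3\).
\end{corollary}

The theorem also limits the equivariant quotients of Real bordism. Hahn and Wilson suggested that \(BP_\R\langle n\rangle\) should be an \(\E_{1+2\sigma}\)-algebra, and Quinn and Zhu have announced a proof of this with Carrick, Hill and Stewart \cite[\S 1]{QuinnZhu}. Passing to underlying spectra shows that this representation cannot be enlarged.

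\begin{corollary}
If \(n\geq 5\) and \(V\) is a real representation of \(C_2\) of dimension at least \(4\), then no form of \(BP_\R\langle n\rangle\) is an \(\E_V\)-algebra over \(MU_\R\).
\end{corollary}

We do not settle the cases \(n=3,4\) at the prime \(2\). Nor do we decide whether a form of \(\BPn\) can be an \(\E_4\)-ring without being an \(\E_4\)-algebra over \(MU\).

The proof begins in Section~\ref{sec:completion}, where we embed a form \(B\) in a commutative ring spectrum \(E\), its \(K(n)\)-localization. This makes a total power operation
\[
P(x)=x^p+(P_1x)\beta+(P_2x)\beta^2+(P_3x)\beta^3+\cdots
\]
available on \(B_*\), with coefficients that may have poles in \(v_n\). Either of the structures in Theorem~\ref{thm:main} prevents poles in \(P_1\) and \(P_2\). In Section~\ref{sec:operations} we derive Adem relations for \(P_2P_1\) and \(P_3P_1\), working modulo \((p,v_1)\).

Section~\ref{sec:extra} contains the main step. Like the result of \cite{BHLSZ} on \(Q_1\), it says that a multiplication controls an operation which it is too weak to define.

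\begin{theorem}\label{thm:introextra}
Let \(p\) be any prime and \(n\geq 3\). If a form \(B\) of \(\BPn\) is an \(\E_5\)-ring or an \(\E_4\)-algebra over \(MU\), then the operation \(P_3\) of \(E\) carries \(B_*\) into the subring \(B_*/(p,v_1)\) of \(E_*/(p,v_1)\).
\end{theorem}

Section~\ref{sec:algebra} is elementary algebra. The elements \(v_1,P_1v_1,\dots,P_1^{n-1}v_1\) generate \(B_*\), so \(P_1^nv_1\) must be a polynomial in them. We show that no polynomial satisfies both Adem relations.

Theorem~\ref{thm:introextra} rests on a fact about five-fold loop maps out of \(\Z\times BU\). Its proof uses different tools from the rest of the paper, chiefly Rezk's logarithm, and is given in Appendix~\ref{sec:appendix}.

\section{Forms of \texorpdfstring{\(\BPn\)}{BP<n>} and their completions}\label{sec:completion}

Given a formal group law \(F\), we write \(v_j\) for the coefficient of \(s^{p^j}\) in its \(p\)-series \([p](s)\), and \(I_j\) for the ideal \((p,v_1,\dots,v_{j-1})\). A commutative ring spectrum always means an \(\E_\infty\)-ring.

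\begin{definition}\label{def:form}
A \emph{form of \(\BPn\)} is a complex orientable, homotopy commutative ring spectrum \(B\) such that \(B_*\) is the polynomial ring on \(v_1,\dots,v_n\) over \(\Z_{(p)}\) or over \(\Z_p\).
\end{definition}

This condition does not depend on the orientation, and it makes every orientation \(MU_{(p)}\to B\) surjective on homotopy after \(p\)-completion. Completion preserves all the structures we consider, so \emph{from now on \(B\) is \(p\)-complete}. Let
\[
E=L_{K(n)}B,\qquad E_*=(v_n^{-1}B_*)^\wedge_{I_n}.
\]

The next statement is a variant of the rigidity theorem of Goerss--Hopkins--Miller \cite{GoerssHopkins}. We prove it using centers, which are also the main tool of \cite{HahnWilson}.

\begin{proposition}\label{prop:rigid}
Suppose that \(B\) is an \(\E_k\)-ring with \(k\geq 2\).
\begin{enumerate}
\item The \(\E_k\)-structure on \(E\) extends to a commutative structure.
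\item If \(B\) is an \(\E_k\)-algebra over a commutative ring spectrum \(R\), then the extension can be chosen so that the unit \(R\to E\) is an \(\E_{k+1}\)-map.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in \(K(n)\)-local spectra and write \(K=K(n)\). For \(j\leq k\), let \(U_j\) be the enveloping algebra of \(E\) as an \(\E_j\)-ring. Thus \(U_1=E\wedge E^{op}\), and by excision \(U_{j+1}\simeq E\wedge_{U_j}E\) \cite[\S 3]{Francis}.

The ring \(K_*E\cong K_*(v_n^{-1}B)\) classifies strict isomorphisms between two formal group laws of height exactly \(n\). It is therefore a filtered colimit of finite \'etale \(K_*\)-algebras, and the spectral sequence
\[
\Tor^{K_*E\otimes K_*E}(K_*E,K_*E)\Rightarrow K_*U_2
\]
is concentrated on the zero line, where it is \(K_*E\). So \(U_2\to E\) is an equivalence. By induction, \(U_k\to E\) is an equivalence.

Let \(\mathfrak Z\) be the center of \(E\) as an \(\E_k\)-ring. It is the \(\E_{k+1}\)-ring which is final among associative algebras acting on \(E\) in the category of \(\E_k\)-rings. Its underlying spectrum is \(\End_{U_k}(E)\) \cite[\S 5.3.1]{HA}, \cite[\S 3]{Francis}. Acting on the unit gives an \(\E_k\)-map \(\mathfrak Z\to E\), which we have just shown to be an equivalence. This extends the structure on \(E\) from \(\E_k\) to \(\E_{k+1}\). Repeating the argument gives compatible extensions at all levels, which proves (1).

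In the situation of (2), \(R\) acts on \(E\) in the category of \(\E_k\)-rings. This action is classified by an \(\E_{k+1}\)-map \(R\to\mathfrak Z\simeq E\).
\end{proof}

We can now treat the two halves of Theorem~\ref{thm:main} together.

\begin{notation}\label{not:standing}
For the rest of the paper, \(n\geq 3\) and \(B\) has one of the structures in Theorem~\ref{thm:main}. By Proposition~\ref{prop:rigid}, we may fix a commutative structure on \(E\) and an \(\E_5\)-map
\[
R\to E
\]
whose image on homotopy is \(B_*\). Here \(R\) is \(p\)-complete with even, torsion-free homotopy, and either \(R=B\) or \(R\) is commutative. We orient \(R\) and give \(E\) the induced orientation, so that the formal group law \(F\) is defined over \(B_*\).

The \emph{weight} \(|x|\) of a homogeneous element is its homotopical degree divided by \(2(p-1)\). Thus \(|v_j|=1+p+\dots+p^{j-1}\). A bar denotes reduction modulo \((p,v_1)\).
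\end{notation}

Two features of the ring \(\bar B_*=\F_p[v_2,\dots,v_n]\) will be used repeatedly. First,
\begin{equation}\label{eq:sparse}
\bar B_*\text{ is zero in weights }1,\dots,p\text{ and }p+2,\dots,2p+1.
\end{equation}
Second, since \(n\geq 3\), both \(\bar B_*\to\bar E_*\) and \(\bar B_*/v_2\to\bar E_*/v_2\) are injective. Hence
\begin{equation}\label{eq:injective}
v_2\text{ acts injectively on }\bar E_*/\bar B_*.
\end{equation}

It will be convenient to adjoin two parameters. Let \(Y\) be the homotopy orbit space of \(K(\Z_p,2)\) by the group \(\mu_{p-1}\subset\Z_p^\times\). Let \(\mathbb S[\epsilon]/\epsilon^{p^2+1}\) be the suspension spectrum of the pointed commutative monoid \(\{0,1,\epsilon,\dots,\epsilon^{p^2}\}\). Put
\[
E'=E^{Y_+}\wedge\mathbb S[\epsilon]/\epsilon^{p^2+1},
\]
and define \(R'\) in the same way. Then \(R'\to E'\) is an \(\E_5\)-map of rings with even, torsion-free homotopy. Its image on homotopy is the subring
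\[
B'_*=B_*\ps{z}[\epsilon]/\epsilon^{p^2+1}\quad\subset\quad E'_*=E_*\ps{z}[\epsilon]/\epsilon^{p^2+1},
\]
where \(|z|=-1\) and \(|\epsilon|=0\). These rings are concentrated in integer weights.

\section{Power operations}\label{sec:operations}

\subsection{The total operation}

Write \(s\) and \(t\) for the Euler classes of the standard line bundles on \(\CP\) and \(BC_p\), and put
\[
\alpha=s^{p-1},\qquad \beta=t^{p-1},\qquad \pser=[p](t)/t=p+v_1\beta+\cdots.
\]
Then \(E^*(B\Sigma_p)=E_*\ps{\beta}/\beta\pser\), a subring of \(E^*(BC_p)\). The commutative structure and the Thom isomorphism give a total power operation
\[
P\co E'^{2k}(Z)\to E'^{2pk}(Z\times B\Sigma_p)
\]
for spaces \(Z\); see \cite{Quillen} and \cite[Chapter VIII]{BMMS}. It is natural and multiplicative, it reduces to the \(p\)th power modulo \(\beta\), and it satisfies
\begin{equation}\label{eq:sum}
P\Big(\sum x_i\Big)=\sum P(x_i)+\pser\cdot\frac{(\sum x_i)^p-\sum x_i^p}{p}.
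\end{equation}
In particular, it is a ring homomorphism modulo \(\pser\). We also have \(P(\epsilon)=\epsilon^p\).

For \(x\in E'_*\ps{s}\), we may choose an \emph{expansion} \(P(x)=\sum x_j\beta^j\) with \(x_0=x^p\). We write \(P_jx\) for \(x_j\), so that \(|P_jx|=p|x|+j\). By \eqref{eq:sparse},
\[
\pser\equiv v_2\beta^{p+1}\mod (p,v_1,\beta^{2p+2}).
\]
Hence \(P_jx\) is well defined modulo \((p,v_1)\) for \(j\leq p+1\), a range which always includes \(j=3\). The element \(P_1x\) is well defined modulo \(p\).

Let \(\Conf\) be the space of unordered configurations of \(p\) points in \(\R^5\). By Cohen's calculation \cite[Part III]{CLM}, the map \(\Conf\to B\Sigma_p\) is an isomorphism on mod-\(p\) homology through degree \(4(p-1)\), and \(\Conf\) has no homology above that degree. Thus
\begin{equation}\label{eq:conf}
E'^*(\Conf)=E'^*(B\Sigma_p)/\beta^3.
\end{equation}

\begin{lemma}\label{lem:regular}
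Every homogeneous \(x\in B'_*\ps{s}\) has an expansion in which \(x_1\) and \(x_2\) lie in \(B'_*\ps{s}\).
\end{lemma}

\begin{proof}
Lift \(x\) to \(R'^*(\CP)\). The restriction of \(P\) to \(\Conf\) is defined for oriented \(\E_5\)-rings and is preserved by the \(\E_5\)-map \(R'\to E'\). Now use \eqref{eq:conf}.
\end{proof}

We always choose expansions of this kind for such \(x\).

We next recall Ando's description of \(P(s)\) \cite{Ando}. Let
\[
\chi=\prod_{i=0}^{p-1}\big(s+_F[i](t)\big)=s\prod_{\zeta\in\mu_{p-1}}(s+_F\zeta t).
\]
This is a power series in \(s\) and \(\beta\) over \(B_*\). It is congruent to \(s^p\) modulo \(\beta\), and its linear term is \(-\beta s\) for odd \(p\) and \(\beta s\) for \(p=2\).

\begin{lemma}\label{lem:unit}
We have \(P(s)=\chi u\), where
\[
u=u(s,t)=1+\sum_{j,k\geq 1}c_{jk}\,\chi^{j(p-1)}\beta^k,\qquad c_{jk}\in E_*,\quad |c_{jk}|=pj+k.
\]
The classes \(\bar c_{j1}\) and \(\bar c_{j2}\) lie in \(\bar B_*\). In particular, \(\bar c_{12}=\bar c_{21}=0\).
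\end{lemma}

\begin{proof}
Let \(L\) be the tautological line bundle and \(\rho\) the permutation representation of \(\Sigma_p\). Both \(P(s)\) and \(\chi\) are pulled back along the zero section from Thom classes of \(L\otimes\rho\). So they differ by a unit \(u\), the ratio of these Thom classes. Restricting to a point of \(B\Sigma_p\) and to \(S^2\subset\CP\) gives \(u(s,0)=u(0,t)=1\).

Modulo \(\pser\), the series \(P(s)\) is a homomorphism of formal group laws that vanishes at \(s=t\). It is therefore invariant under \(s\mapsto s+_Ft\). Over the domain \(E_*\ps{t}/\pser\), an invariant series is a series in \(\chi\): subtract the constant term, divide by \(\chi\), and repeat. Since \(u-1\) is divisible by \(\beta\), it is determined by its reduction modulo \(\pser\). With the grading, this gives the stated form.

The claim about \(\bar c_{j1}\) and \(\bar c_{j2}\) follows from Lemma~\ref{lem:regular} for \(x=s\), and the last claim follows from \eqref{eq:sparse}.
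\end{proof}

\begin{definition}
Let \(\theta=\bar c_{13}\in\bar E_*\), an element of weight \(p+3\).
\end{definition}

\subsection{Generators}

The following choice of generators goes back to Strickland at the prime \(2\) \cite{Strickland}.

\begin{lemma}\label{lem:generators}
Let \(w_1=v_1\), and let \(w_{j+1}\in B_*\) be the coefficient of \(\beta\) in an expansion of \(P(w_j)\). Then \(B_*=\Z_p[w_1,\dots,w_n]\) and \(\bar w_2=-\bar v_2\).
\end{lemma}

\begin{proof}
Let \(1\leq j<n\) and work modulo \((I_{j+1},\beta^2)\), where \(P\) is a ring homomorphism. Write \([p](s)=\sum a_is^i\) and \(h(s)=P(s)\). Naturality gives
\[
h\big([p](s)\big)=\sum P(a_i)h(s)^i.
\]
For \(i<p^{j+1}\) we have \(a_i\in I_{j+1}\), so the \(i\)th term on the right is \(\beta P_1(a_i)s^{pi}\). The later terms are divisible by \(s^{p^{j+1}+1}\). Comparing coefficients of \(\beta s^{p^{j+1}}\), we get
\[
P_1v_j\equiv -v_{j+1}\mod I_{j+1}.
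\]
By multiplicativity and \eqref{eq:sum}, \(P_1\) induces a linear map on the indecomposables of \(B_*/p\). The result follows.
\end{proof}

\subsection{Two Adem relations}

Put \(q=p(p-1)\).

\begin{proposition}\label{prop:adem}
Let \(x\in E'_*\) be homogeneous, with expansion \(P(x)=\sum x_j\beta^j\). In \(\bar E'_*\) we have
\begin{align}
P_2x_1&=w_2x^qx_1,\label{eq:adem2}\\
P_3x_1&=w_2x^qx_2-|x|\,\theta x^{p^2}+r(x),\label{eq:adem3}
\end{align}
where
\[
r(x)=\begin{cases}
-\frac12w_2x^{p(p-2)}x_1^2& p\geq 5,\\[2pt]
-\frac12w_2x^{3}x_1^2-x_2^3& p=3,\\[2pt]
P_1x_2+c\,w_2x_1^2\quad\text{for some }c\in\F_2& p=2.
\end{cases}
\]
\end{proposition}

\begin{proof}
In this proof \(s\) and \(t\) are the Euler classes on two copies of \(BC_p\), and \(P^s\) and \(P^t\) are the corresponding operations. Let \(x\) have cohomological degree \(2k\), so that \(k=-(p-1)|x|\).

The \(p^2\)th extended power of \(x\), restricted to \(BC_p\times BC_p\) and untwisted by the Thom class of \(k\rho\otimes\rho\), is symmetric in \(s\) and \(t\). The class \(P^tP^sx\) is the same extended power, untwisted instead by \(P^t\) of the Thom class of \(k\rho\). The two Thom classes differ by \(\prod_iu([i](s),t)^k=u^{k(p-1)}\). Hence
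\begin{equation}\label{eq:symmetric}
u(s,t)^{(p-1)^2|x|}\cdot P^tP^sx\quad\text{is symmetric in }\alpha\text{ and }\beta.
\end{equation}

We expand this modulo \((p,v_1)\), through total degree \(p+3\) in \(\alpha\) and \(\beta\). The coefficient of \(\alpha^i\beta^j\) is well defined when \(i,j\leq p+1\). By \eqref{eq:sum},
\[
P^tP^sx=\sum_jP^t(x_j)(\chi u)^{j(p-1)}+v_2\beta^{p+1}(T_1\alpha+T_2\alpha^2+\cdots),
\]
where \(T_1=x^qx_1\), and \(T_2=x^qx_2-\frac12x^{p(p-2)}x_1^2\) for odd \(p\), while \(T_2=x^2x_2\) for \(p=2\). The term with \(j=0\) is \(x^{p^2}+x_1^p\beta^p+\cdots\). Let
\[
\eta=\alpha(\alpha-\beta)^{p-1}=\sum_{i=1}^p\alpha^i\beta^{p-i}.
\]
By \eqref{eq:sparse} and Lemma~\ref{lem:unit}, the series \((\chi u)^{p-1}\) agrees with \(\eta\) below degree \(2p+1\), and its coefficients in degree \(2p+1\) lie in \(\F_p\cdot v_2\). In our range, the first factor in \eqref{eq:symmetric} is
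\[
1+|x|(\bar c_{11}\beta+\theta\beta^3)\eta,\qquad \bar c_{11}\in\F_p\cdot v_2.
\]

In \eqref{eq:symmetric}, the coefficient of \(\alpha\beta^{p+1}\) is now seen to be \(P_2x_1+v_2T_1\), and that of \(\alpha^{p+1}\beta\) is zero. This gives \eqref{eq:adem2}.

For \(p\geq 5\), the coefficient of \(\alpha^2\beta^{p+1}\) is \(P_3x_1+v_2T_2+|x|\theta x^{p^2}\), and that of \(\alpha^{p+1}\beta^2\) is zero. For \(p=3\), the term \(x_2^3\eta^2\) adds \(x_2^3\) to the first coefficient and nothing to the second. For \(p=2\), the term \((P_1x_2)\beta\eta^2\) adds \(P_1x_2\) to the first, and all the remaining contributions to either lie in \(\F_2\cdot v_2x_1^2\). This gives \eqref{eq:adem3}.
\end{proof}

\section{The third operation has no poles}\label{sec:extra}

\begin{definition}
For homogeneous \(x\in B'_*\ps{s}\), the \emph{polar part} \(\kappa(x)\) is the class of \(P_3x\) in the \(\bar B'_*\ps{s}\)-module \((\bar E'_*/\bar B'_*)\ps{s}\). In this section, \(\theta\) also denotes its own class in that module.
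\end{definition}

\begin{lemma}\label{lem:kappa}
The polar part has the following properties.
\begin{enumerate}
\item It is additive, and \(\kappa(xy)=x^p\kappa(y)+y^p\kappa(x)\).
\item For \(x\in B'_*\), we have \(\kappa(P_1x)=-|x|\theta x^{p^2}\).
\item The class \(\kappa(x)\) depends only on \(x\) modulo \((p,v_1)\).
\item We have \(\kappa(\epsilon)=0\), and \(\kappa(\alpha)\equiv-\theta\alpha^{2p}\) modulo \(\alpha^{3p}\).
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:regular}, all the terms in the sum and product formulas for \(P_3\), other than those displayed, lie in \(\bar B'_*\ps{s}\). This gives (1), and (2) follows in the same way from \eqref{eq:adem3}. By \eqref{eq:sum}, \(P_1(p)\equiv -v_1\) modulo \(p\). So (2) gives \(\kappa(v_1)=0\), and (3) follows from (1). Finally, Lemma~\ref{lem:unit} shows that \(\kappa(s)\equiv\theta s^{p^2}\) modulo \(s^{p(2p-1)}\), and \(\kappa(\alpha)=-s^{p(p-2)}\kappa(s)\).
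\end{proof}

So far we have used only the \(p\)-fold products in the \(\E_5\)-structure. The rest of that structure enters through the following statement, which is proved in Appendix~\ref{sec:appendix}. For a series \(g(s)\), let
\[
Ng=\prod_{i=0}^{p-1}g\big(s+_F[i](t)\big).
\]
Let \(\cD=E'_*\ps{\beta}/\pser\). Multiplication by \(\beta^3\) identifies \(\cD\) with the ideal \((\beta^3)\) of \(E'^*(B\Sigma_p)\).

\begin{proposition}\label{prop:key}
Let \(x\in B'_0\). There is a unit \(g\in B'_*\ps{s}\) of degree zero with \(g(0)=1+\epsilon x\), and a series \(W(y)=\sum W_jy^j\) over \(\cD\), such that
\[
P(g)=Ng\cdot\big(1+\beta^3W(\chi)\big)\qquad\text{and}\qquad W_{2p-2}\in(p,v_1,\beta).
\]
\end{proposition}

\begin{corollary}\label{cor:degreezero}
For \(x\in B'_0\), we have \(\kappa(P_2x)=\theta(P_1x)^p\).
\end{corollary}

\begin{proof}
Take \(g\) as in Proposition~\ref{prop:key}. For degree reasons it is a series in \(\alpha\). The series \(Ng\) has coefficients in \(B'_*\), so \(\kappa(g)=g^p\,\bar W(s^p)\), where \(\bar W\) is the reduction of \(W\) modulo \((p,v_1,\beta)\). Let \(G=g(0)g^{p-1}\). Then
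\[
\kappa(G)/G^p=\kappa(g(0))/g(0)^p-\bar W(s^p),
\]
and so the coefficient of \(\alpha^{2p}=(s^p)^{2p-2}\) in \(\kappa(G)/G^p\) is zero.

Setting \(s=0\) in Proposition~\ref{prop:key} shows that \(P(1+\epsilon x)\equiv G(t)\) modulo \(\beta^3\). Therefore
\[
G\equiv 1+\epsilon^p\big(x^p+(P_1x)\alpha+(P_2x)\alpha^2\big)\mod(p,v_1,\alpha^3).
\]
Since \(\epsilon^{p^2+1}=0\), Lemma~\ref{lem:kappa} shows that the coefficient of \(\alpha^{2p}\) in \(\kappa(G)/G^p\) is \(\epsilon^{p^2}\big(\kappa(P_2x)-\theta(P_1x)^p\big)\). This proves the claim when \(x\) does not involve \(\epsilon\). The general case follows because both sides are additive in \(x\), and both are multiplied by \(\epsilon^{p^2}\) when \(x\) is multiplied by \(\epsilon\).
\end{proof}

We can now prove a sharper version of Theorem~\ref{thm:introextra}.

\begin{theorem}\label{thm:extra}
The element \(\theta\in\bar E_*\) is zero, and \(P_3\) carries \(B_*\) into \(\bar B_*\).
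\end{theorem}

\begin{proof}
For homogeneous \(x\in B'_*\), define
\[
\Lambda(x)=\kappa(P_2x)+(|x|-1)\theta(P_1x)^p.
\]
Corollary~\ref{cor:degreezero} says that \(\Lambda\) vanishes in weight zero. Applying Lemma~\ref{lem:kappa} to the formula \(P_2(xy)=x^pP_2y+P_1x\,P_1y+y^pP_2x\), we find
\[
\kappa(P_2(xy))=x^{p^2}\big(\kappa(P_2y)-|x|\theta(P_1y)^p\big)+y^{p^2}\big(\kappa(P_2x)-|y|\theta(P_1x)^p\big).
\]
It follows that
\[
\Lambda(xy)=x^{p^2}\Lambda(y)+y^{p^2}\Lambda(x).
\]

Since \(|w_j|\equiv 1\) modulo \(p\), we have \(\Lambda(w_j)=\kappa(P_2w_j)\). By \eqref{eq:adem2}, \(P_2w_2=0\) and \(P_2w_3=w_2^{q+1}w_3\). By Lemma~\ref{lem:kappa}, \(\kappa(w_2)=0\) and \(\kappa(w_3)=-\theta w_2^{p^2}\). Thus
\[
\Lambda(w_2)=0\qquad\text{and}\qquad\Lambda(w_3)=-w_2^{p(q+1)+p^2}\theta.
\]

The element \(w_2z^{p+1}\) has weight zero, so \(w_2^{p^2}z^{p^3}\Lambda(z)=0\). By \eqref{eq:injective}, this gives \(\Lambda(z)=0\). The element \(w_3z^{|w_3|}\) also has weight zero, and we conclude that \(\Lambda(w_3)=0\). Using \eqref{eq:injective} again, we see that \(\theta\) lies in \(\bar B_*\). It has weight \(p+3\), so it is zero by \eqref{eq:sparse}.

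Lemma~\ref{lem:kappa} now shows that \(\kappa\) vanishes on all the \(w_j\), and hence on \(B_*\).
\end{proof}

\section{The top relation}\label{sec:algebra}

Write
\[
v=w_2,\qquad a=w_{n-1},\qquad b=w_n,\qquad f=w_{n+1}.
\]
When \(n=3\), the elements \(v\) and \(a\) coincide. By Lemma~\ref{lem:generators}, \(f\) is a polynomial in \(w_1,\dots,w_n\), of weight \(p|b|+1\). So
\begin{equation}\label{eq:f}
f=\lambda w_1b^p+\sum_{i=0}^{p-1}f_ib^i,\qquad \lambda\in\Z_p,\quad f_i\in\Z_p[w_1,\dots,w_{n-1}].
\end{equation}

By Theorem~\ref{thm:extra}, we may regard \(P\) as a function
\[
P\co B_*\to\bar B_*[\beta]/\beta^4=\F_p[w_2,\dots,w_n][\beta]/\beta^4,
\]
and all formulas in this section are read in that ring. We can compute \(P(f)\) in two ways: by substituting in \eqref{eq:f}, or by applying Proposition~\ref{prop:adem} to \(x=b\). Since \(P_2b=va^qb\), the second method gives
\begin{align}
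P_2f&=vb^q\bar f,\label{eq:top2}\\
P_3f&=v^2a^qb^{q+1}+r(b).\label{eq:top3}
\end{align}
We will show that the two answers cannot agree.

We first record how \(b\) can appear in \(P\) of a generator.

\begin{lemma}\label{lem:degrees}
We have \(P(w_1)=v\beta\). For \(j\leq n-2\), the series \(P(w_j)\) does not involve \(b\), and neither does \(P(a)-b\beta\). In
\[
P(b)=b^p+\bar f\beta+va^qb\,\beta^2+(P_3b)\beta^3,
\]
the polynomial \(\bar f\) has degree at most \(p-1\) in \(b\), and \(P_3b\) has degree at most \(2\) in \(b\).
\end{lemma}

\begin{proof}
The bound on \(P_3b\) at odd primes follows from \eqref{eq:adem3} with \(x=a\). Everything else follows from \eqref{eq:sparse} by comparing weights. For example, \(P_2a\) and \(P_3a\) have weights \(|b|+1\) and \(|b|+2\), and \(\bar B_*\) is zero in weights \(1\) and \(2\).
\end{proof}

\subsection{Odd primes}

\begin{proposition}\label{prop:odd}
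If \(p\) is odd and \(n\geq 3\), then \eqref{eq:top2} and \eqref{eq:top3} cannot both hold.
\end{proposition}

\begin{proof}
Since \(p+1\geq 4\), the function \(P\) is a ring homomorphism. The first term of \eqref{eq:f} is sent to \(\lambda vb^{p^2}\beta\), which does not affect \(P_2f\) or \(P_3f\). By Lemma~\ref{lem:degrees}, \(P_k(f_ib^i)\) has degree at most \(pi+k\) in \(b\). So for \(k=2,3\), only the term \(f_{p-1}b^{p-1}\) can contribute a power of \(b\) higher than \(b^q\) to \(P_kf\).

We claim that \(\bar f\) has degree at most \(1\) in \(b\). The left side of \eqref{eq:top2} has degree at most \(q+2\), so \(\bar f_i=0\) for \(i>2\). Comparing coefficients of \(b^{q+2}\) gives
\[
v\bar f_2=\Big(\frac12\frac{\partial^2\bar f_{p-1}}{\partial a^2}\Big)^p.
\]
If \(p>3\), the right side is zero. If \(p=3\), then \(\bar f_2\) has weight \(3|a|+2\), so it has degree at most \(2\) in \(a\). The right side is then independent of \(a\). Hence \(\bar f_2\) is independent of \(a\), and the right side is zero again. This proves the claim.

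It follows that \(r(b)\) has degree at most \(q\) in \(b\). By \eqref{eq:top3}, the coefficient of \(b^{q+1}\) in \(P_3f\) must be \(v^2a^q\).

The claim also shows that \(f_{p-1}\equiv w_1e\) modulo \(p\), for some \(e\in\Z_p[w_1,\dots,w_{n-1}]\) of weight \(p|a|+1\). Thus
\[
P(f_{p-1}b^{p-1})=v\beta\,P(e)P(b)^{p-1}.
\]
The coefficients of \(\beta\) and \(\beta^2\) in \(P(b)^{p-1}\) have degree at most \(q-p+1\) in \(b\), so they do not contribute to \(b^{q+1}\beta^3\). We conclude that the coefficient of \(b\beta^2\) in \(P(e)\) is \(va^q\).

By Lemma~\ref{lem:degrees} and Taylor's formula, this coefficient is the value of \(P_1(\partial e/\partial a)\) at \(b=0\). Now \(e\) has degree at most \(p\) in \(a\), so \(\partial e/\partial a\) is congruent modulo \(p\) to a sum of terms \(ma^i\) with \(i\leq p-2\) and \(m\in\Z_p[w_1,\dots,w_{n-2}]\). The value of \(P_1(ma^i)\) at \(b=0\) is \((P_1m)a^{pi}\), and \(P_1m\) has degree at most \(1\) in \(a\). So the coefficient has degree at most \(p(p-2)+1<q\) in \(a\), a contradiction.
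\end{proof}

\subsection{The prime \texorpdfstring{\(2\)}{2}}

\begin{proposition}\label{prop:two}
If \(p=2\) and \(n\geq 5\), then \eqref{eq:top2} and \eqref{eq:top3} cannot both hold.
\end{proposition}

\begin{proof}
We compare coefficients of \(b^3\). On the right side of \eqref{eq:top2}, this coefficient is \(v\bar f_1\). On the right side of \eqref{eq:top3} it is \(v^2a^2\). Indeed, the coefficient of \(\beta^2\) in the expansion of \(P(b)\) is \(va^2b+w_1m\) modulo \(2\) for some \(m\in B_*\), so
\[
r(b)=a^4(w_3b^2+v^2\bar f)+v\bar m^2+cv\bar f^2
\]
has no \(b^3\) term.

For the left sides, note that \(|f_1|=2|a|+2\) and \(|f_0|=4|a|+3\). So we can write
\[
f_1=\lambda'w_1^2a^2+Ua+V,\qquad f_0=\sum_{i=0}^4C_ia^i,
\]
with \(\lambda'\in\Z_2\) and with \(U\), \(V\) and the \(C_i\) in \(\Z_2[w_1,\dots,w_{n-2}]\). By \eqref{eq:sum},
\[
P(f)=P(\lambda w_1)P(b)^2+P(f_1)P(b)+P(f_0)+v\bar f_1\bar f_0b\,\beta^3.
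\]
The first term involves only even powers of \(b\), and the last is linear in \(b\). By Lemma~\ref{lem:degrees}, the series \(P(f_1)-b\beta P(U)\) does not involve \(b\). So the coefficient of \(b^3\) in the second term is \(\beta P(U)\). In the third term it is \(\bar C_3^2\beta^3\). We obtain the equations
\begin{equation}\label{eq:U}
P_1U=v(\bar Ua+\bar V),\qquad P_2U=v^2a^2+\bar C_3^2.
\end{equation}

Let \(d=w_{n-2}\). Since \(n\geq 5\), we have \(|d|\geq 7\), and \(|U|=2|d|+3\). Hence
\[
U=U_2d^2+U_1d+U_0,\qquad U_i\in\Z_2[w_1,\dots,w_{n-3}].
\]
Modulo \(\beta^3\), the series \(P(U_i)\) and \(P(d)-a\beta\) do not involve \(a\), for reasons of weight. Comparing coefficients of \(a^2\) in the second equation of \eqref{eq:U} gives \(\bar U_2^2=v^2\). Thus \(\bar U\) has degree \(2\) in \(d\). Comparing coefficients of \(a\) in the first equation gives \(\bar U_1^2=v\bar U\). The left side of this does not involve \(d\), a contradiction.
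\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Any of the structures in the statement puts us in the situation of Notation~\ref{not:standing}, where \eqref{eq:top2} and \eqref{eq:top3} hold. This contradicts Proposition~\ref{prop:odd} or Proposition~\ref{prop:two}.
\end{proof}

\begin{remark}
The contradiction comes from the need to express \(w_{n+1}\) in terms of the earlier generators. No such relation exists in \(BP_*\), and the argument gives no obstruction for \(BP\).
\end{remark}

\appendix

\section{Five-fold loop maps and the logarithm}\label{sec:appendix}

In this appendix we prove Proposition~\ref{prop:key}. Two of the ideas are borrowed. Chadwick and Mandell studied \(\E_k\)-orientations through the cohomology of the deloopings of \(BU\) \cite{ChadwickMandell}. Ando, Hopkins and Rezk used the logarithm to turn the existence of structured maps into congruences \cite{AHR}.

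Let \(X_k=\Omega^\infty\Sigma^kku\), so that \(X_0=\Z\times BU\) and \(X_6=BU\langle 6\rangle\). We use the following calculation of Singer and Wilson \cite{Singer, Wilson}: the ring \(H^*(X_6;\Z_{(p)})\) is polynomial on generators of even degree. Consequently, \(H^*(X_5;\Z_{(p)})\) is exterior on their suspensions.

\subsection{Extending a unit}

\begin{lemma}\label{lem:extend}
For every unit in \(\pi_0R'\), there is a five-fold loop map \(X_0\to GL_1R'\) that sends \(1\in\pi_0X_0\) to that unit.
\end{lemma}

\begin{proof}
We need a pointed map \(X_5\to B^5GL_1R'\) with a given effect on \(\pi_5\), and we lift it up the Postnikov tower of the target. The obstructions are pullbacks of \(k\)-invariants, and they lie in \(H^{i+6}(X_5;\pi_iR')\) for \(i\geq 1\).

There is an \(\E_5\)-map from \(R'\) to a rational commutative ring spectrum \(Q\) that is injective on homotopy. If \(R\) is commutative we rationalize \(R'\), and if \(R=B\) we rationalize \(E'\). The spectrum \(gl_1Q\) has rational homotopy in positive degrees, so its \(k\)-invariants vanish. Each obstruction therefore maps to zero in \(H^{i+6}(X_5;\pi_iQ)\). Since the \(p\)-local homology of \(X_5\) is free, the obstruction is itself zero.
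\end{proof}

Given \(x\in B'_0\), lift \(1+\epsilon x\) to a unit of \(\pi_0R'\) and apply the lemma. Let \(\phi\co X_0\to GL_1E'\) be the resulting five-fold loop map, and put
\[
g=\phi(L)\in E'^0(\CP).
\]
This is a unit of \(B'_*\ps{s}\), and \(g(0)=1+\epsilon x\).

The infinite loop structure on \(X_0\) is given by direct sum. Since \(\phi\) is an \(\E_5\)-map, the classes \(P(g)\) and \(\phi(L\otimes\rho)\) agree on \(\CP\times\Conf\). Restricting to \(\CP\times BC_p\), where \(L\otimes\rho\) is a sum of line bundles, shows that \(\phi(L\otimes\rho)=Ng\). By \eqref{eq:conf}, \(P(g)/Ng\equiv 1\) modulo \(\beta^3\).

The ring \(\cD\ps{s}\) is free over \(\cD\ps{\chi}\) on the basis \(1,s,\dots,s^{p-1}\), and \(N\) is the norm of this extension. By Lemma~\ref{lem:unit}, the image of \(P(g)\) in \(\cD\ps{s}\) also lies in \(\cD\ps{\chi}\). Hence
\begin{equation}\label{eq:W}
P(g)=Ng\cdot\big(1+\beta^3W(\chi)\big)
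\end{equation}
for some \(W\in\cD\ps{y}\). It remains to show that \(W_{2p-2}\in(p,v_1,\beta)\).

\subsection{Second derivatives}

Let \(T=L_{K(1)}E'\). Since \((p,v_1)\) is a regular sequence in \(E'_*\), the ring \(T_*=(v_1^{-1}E'_*)^\wedge_p\) is torsion-free. Let \(\partial\) be the invariant derivation of \(F\), normalized so that \(\partial s\equiv 1\) modulo \(s\).

\begin{lemma}\label{lem:second}
If \(\gamma\co X_0\to\Omega^\infty T\) is a five-fold loop map, then \(\gamma(L)=\partial^2h\) for some \(h\in T_*\ps{s}\).
\end{lemma}

\begin{proof}
The class \(\gamma(L)\) is pulled back along the map \(\Sigma^5\CP_+\to X_5\) adjoint to \(L\). The Atiyah--Hirzebruch spectral sequences for \(T^*(X_6)\) and \(T^*(X_5)\) collapse. So \(T^*(X_5)\) is topologically generated, as an algebra, by suspensions of classes from \(X_6\). Products vanish on a suspension, and hence \(\gamma(L)\) is pulled back along \(\Sigma^6\CP_+\to X_6\).

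The map \(X_6\to BSU\) has fiber \(K(\Z,3)\), which is \(K(1)\)-acyclic \cite{AndersonHodgkin}, so it is an isomorphism on \(T\)-cohomology. The map \(T^*(BU)\to T^*(BSU)\) is onto. Therefore
\[
\gamma(L)=c\big((L_1-1)(L_2-1)(L_3-1)L\big)\in\tilde T^6(S^2\wedge S^2\wedge S^2\wedge\CP_+)
\]
for some \(c\in\tilde T^6(BU)\), where \(L_i\) is the Hopf bundle on the \(i\)th sphere.

The operation \(V\mapsto c((L_1-1)V)\) is the double looping of \(c\), so it is additive. Let \(h(s)\) be its value on \(L\), and let \(e_i\) be the Euler class of \(L_i\), so that \(e_i^2=0\). The value of the operation on \((L_2-1)(L_3-1)L\) is
\[
h(s+_Fe_2+_Fe_3)-h(s+_Fe_2)-h(s+_Fe_3)+h(s)=e_2e_3\,\partial^2h.\qedhere
\]
\end{proof}

The series \(\pser=p+v_1\beta+\cdots\) has a unique root \(\beta\) in \(pT_*\), and this root satisfies
\begin{equation}\label{eq:root}
\beta/p\equiv -v_1^{-1}\mod p.
\end{equation}
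It defines a ring map \(\cD\to T_*\). The composite of \(P\) with this map is the Frobenius lift \(\psi\) of the \(K(1)\)-local commutative ring spectrum \(T\). Rezk \cite[Theorem 1.9]{Rezk} constructed a map of spectra \(\ell\co gl_1T\to T\) whose effect on \(T^0(Z)^\times\) is
\[
\ell(g)=\frac1p\log\frac{g^p}{\psi(g)}.
\]

By Lubin's theorem \cite{Lubin}, there is a formal group law \(F'\) over \(\cD\) for which \(\chi\co F\to F'\) is a homomorphism. Modulo \(\beta\), it is the Frobenius twist of \(F\). Let \(\partial'\) be its normalized invariant derivation. Since the linear term of \(\chi\) is \(\pm\beta s\), we have
\begin{equation}\label{eq:chain}
\partial(H\circ\chi)=\pm\beta\,(\partial'H)\circ\chi.
\end{equation}

\begin{lemma}\label{lem:Wsecond}
There is a series \(H\in T_*\ps{y}\) with \(W\equiv\partial'^2H\) modulo \(p^2\).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:second}, applied to \(\ell\circ\phi\), we have \(\ell(g)=\partial^2h\) for some \(h\). Let
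\[
\Tr h=\sum_{i=0}^{p-1}h\big(s+_F[i](t)\big)
\]
be the trace from \(T_*\ps{s}\) to \(T_*\ps{\chi}\). It commutes with \(\partial\). Modulo \(p\), it is the trace from \((T_*/p)\ps{s}\) to \((T_*/p)\ps{s^p}\), which is zero. So \(\Tr h=-\beta H(\chi)\) for some \(H\in T_*\ps{y}\).

Since \(\psi(g)\) is a series in \(\chi\), its norm is \(\psi(g)^p\). Applying \(\Tr\) to Rezk's formula gives \(\Tr\ell(g)=\log(Ng/\psi(g))\). By \eqref{eq:W} and \eqref{eq:chain},
\[
\log\big(1+\beta^3W(\chi)\big)=-\partial^2\Tr h=\beta^3(\partial'^2H)(\chi).
\]
As \(\beta\) is a unit multiple of \(p\), the left side is congruent to \(\beta^3W(\chi)\) modulo \(p^5\).
\end{proof}

\subsection{Returning from height one}

Lemma~\ref{lem:Wsecond} holds only after inverting \(v_1\), whereas we want a conclusion modulo \(v_1\). The passage is possible because the Frobenius twist in \(F'\) supplies more powers of \(v_1\) than integration removes.

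\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let \(\cO=\cD/\beta=E'_*/p\), regarded as a subring of \(T_*/p=\cO[v_1^{-1}]\). We must show that \(W_{2p-2}\) reduces to an element of \(v_1\cO\).

Let \(\omega=\sum m_jy^j\,dy\) be the invariant differential of \(F'\), with \(m_0=1\). In \(\cO\) we have \(m_j=[\mathbb{CP}^j]^p\). These classes have the following properties.
\begin{enumerate}
\item If \(p\) is odd, then \(m_j\in v_1^p\cO\) for \(0<j<2p-1\), and \(m_{2p-1}=0\). Both statements hold for degree reasons in \(B_*\).
\item If \(p=2\), then \(m_1=v_1^2\), \(m_2\in v_1^4\cO\) and \(m_3\in v_1^6\cO\). The last statement holds because \([\mathbb{CP}^3]\) is decomposable modulo \(2\).
\end{enumerate}

Take \(H\) as in Lemma~\ref{lem:Wsecond}, and write
\[
W\omega=\sum a_jy^j\,dy,\quad a_j\in\cD,\qquad\qquad\partial'H=\sum h_jy^j,\quad h_j\in T_*.
\]
The lemma says that \(a_{j-1}\equiv jh_j\) modulo \(p^2\). So \(h_j\) reduces to an element of \(\cO\) whenever \(j\) is prime to \(p\). The element \(a_{p-1}\) reduces to zero in \(\cO\), so it lies in \(\beta\cD\). By \eqref{eq:root}, \(h_p\) reduces to an element of \(v_1^{-1}\cO\).

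The form \((\partial'H)\omega=dH\) is exact. Its coefficient of \(y^{2p-1}\,dy\) therefore vanishes in \(T_*/p\):
\[
h_{2p-1}=-\sum_{j=0}^{2p-2}h_jm_{2p-1-j}.
\]
Each term with \(j>0\) lies in \(v_1^{p-1}\cO\). The term with \(j=0\) is zero for odd \(p\). For \(p=2\), the coefficient of \(y\,dy\) also vanishes, giving \(h_0v_1^2=h_1\); so this term lies in \(v_1^4\cO\).

It follows that \(h_{2p-1}\in v_1\cO\), and hence that \(a_{2p-2}\in v_1\cO\). Since \(a_{2p-2}\equiv W_{2p-2}\) modulo \(v_1\cO\), the proof is complete.
\end{proof}

\end{document}
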